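\documentclass[10pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\setenumerate[0]{label=(\roman*)}

\newtheorem{thm}{Theorem}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemm}[thm]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\NC}{\mathcal N}
\newcommand{\PC}{\mathcal P}
\newcommand{\TC}{\mathcal T}
\newcommand{\RC}{\mathcal R}
\newcommand{\Ball}{\mathbf B}
\newcommand{\dd}{\mathbf d}
\newcommand{\K}{\mathsf K}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}

\title[Projections without transversality]{Projections of discretized sets:\\ a linear gain without transversality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the discretized projection theorem of Bourgain and He for random subspaces that are only required to avoid the constraining pencils. These pencils are exactly the linear obstructions to a gain. In every dimension and rank, the gain in the exponent is $c_n\kappa(n-\alpha)$, where $\alpha$ is the dimension of the set and $\kappa$ is the non-concentration exponent. This is optimal up to the value of $c_n$.
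\end{abstract}

\maketitle

\section{Introduction}

A set of dimension $\alpha$ in $\R^n$ is expected to have projections of dimension at least $\frac mn\alpha$ on most $m$-planes of a non-degenerate family. A projection theorem is called supercritical if it beats this exponent. Bourgain~\cite{Bou} proved such a theorem for $m=1$ and He~\cite{He} for every $m$. In He's theorem the random $m$-plane must be transverse to any given subspace of complementary dimension, and the gain is an unspecified positive number. The purpose of this paper is to remove the transversality and to find the order of magnitude of the gain.

\subsection{Statement of the main result}
Fix integers $0<m<n$. We write $\NC_\delta(A)$ for the covering number of $A$ by $\delta$-balls and $\pi_V$ for the orthogonal projection onto a subspace $V$. Given a subspace $W\subset\R^n$ with $0<\dim W<n$, put $r=\lfloor\frac mn\dim W\rfloor+1$ and
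\[
\PC(W,\rho)=\{V\in\Gr(\R^n,m)\mid \text{the $r$-th largest singular value of $\pi_V|_W$ is}\le\rho\}.
\]
This is a $\rho$-thickening of the \emph{constraining pencil}
\[
\PC(W,0)=\{V\mid \dim\pi_V(W)\le\tfrac mn\dim W\}.
\]

\begin{thm}\label{thm:main}
Let $c_n=n^{-4}6^{-n-1}$. For any $0<\alpha<n$ and $\kappa>0$ there is $\epsilon>0$ with the following property for all small $\delta>0$. Suppose that $A\subset\Ball(0,1)\subset\R^n$ and a probability measure $\mu$ on $\Gr(\R^n,m)$ satisfy
\begin{gather}
\NC_\delta(A)\ge\delta^{-\alpha+\epsilon},\label{eq:size}\\
\NC_\delta(A\cap\Ball(x,\rho))\le\delta^{-\epsilon}\rho^\kappa\NC_\delta(A)\qquad(\rho\ge\delta,\ x\in\R^n),\label{eq:ncA}\\
\mu(\PC(W,\rho))\le\delta^{-\epsilon}\rho^\kappa\qquad(\rho\ge\delta,\ 0<\dim W<n).\label{eq:ncmu}
\end{gather}
Then, for all $V$ outside a set of $\mu$-measure at most $\delta^\epsilon$, every $A'\subset A$ with $\NC_\delta(A')\ge\delta^\epsilon\NC_\delta(A)$ satisfies
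\[
\NC_\delta(\pi_V(A'))\ge\delta^{-\frac mn\alpha-c_n\kappa(n-\alpha)}.
\]
\end{thm}

This improves \cite[Theorem 1]{He} in two ways. The first is that the gain is explicit and linear in $\kappa$.

The second is that the hypothesis on $\mu$ is weaker. He assumes the bound \eqref{eq:ncmu} for the sets $\{V\mid|\det\pi_V|_{W'}|\le\rho\}$ with $\dim W'=m$, which are thickened Schubert hypersurfaces. Such a set contains $\PC(W,\rho)$ whenever $W'\subset W$ or $W\subset W'$, so his assumption implies ours. The converse fails as soon as $m(n-m)>n$. In that case the codimension $(\dim W-r+1)(m-r+1)$ of $\PC(W,0)$ is always at least $2$. A smooth measure \emph{carried by} a Schubert hypersurface then satisfies \eqref{eq:ncmu} with $\kappa=1$.

Both improvements are essentially best possible.

\begin{prop}\label{pr:ex}
Let $0<\kappa\le1$ and $\epsilon>0$, and let $\delta$ be small.
\begin{enumerate}
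\item For $0<\dim W<n$ and $0<w\le1$ there are $\alpha\in(0,n)$ and a set $A$ satisfying \eqref{eq:size} and \eqref{eq:ncA} such that $\NC_\delta(\pi_VA)\ll\delta^{-\frac mn\alpha}$ for all $V\in\PC(W,\delta^w)$.
\item For $\kappa\le\alpha<n$ there is a set $A$ satisfying \eqref{eq:size} and \eqref{eq:ncA} such that $\NC_\delta(\pi_VA)\ll\delta^{-\frac mn\alpha-\frac1n\kappa(n-\alpha)}$ for all $V$.
\end{enumerate}
\end{prop}

Thus a measure that yields a gain for every $\alpha$ has to avoid every constraining pencil, and $c_n$ cannot be replaced by anything larger than $1/n$. We do not determine the best constant. Our proof also gives no explicit value for the tolerance $\epsilon$.

\subsection{Fractal geometric consequences}

\begin{coro}\label{cr:haus}
Let $\mu$ be a probability measure on $\Gr(\R^n,m)$ with $\mu(\PC(W,\rho))\le C\rho^\kappa$ for all $\rho>0$ and $0<\dim W<n$. If $A\subset\R^n$ is analytic and $\dim_{\mathrm H}A=\alpha\in(0,n)$, then for $\mu$-almost every $V$,
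\[
\dim_{\mathrm H}\pi_V(A)\ge\frac mn\alpha+c_n\min\{\kappa,\alpha\}(n-\alpha).
\]
\end{coro}

Let us compare this with later work. In the plane, the sharp exponent $\min\{\alpha,\frac{\alpha+\kappa}2,1\}$ is due to Ren and Wang~\cite{RW}, building on Orponen and Shmerkin~\cite{OS}, and the corollary adds nothing there. Cs\"ornyei and Stull~\cite{CS} extended the planar incidence bound to hyperplanes, which corresponds to $m=1$, for families of directions of dimension greater than $n-2$. In arbitrary rank, Orponen and Shmerkin~\cite{OS2} and Cohen, Shmerkin, Wang and Zakharov~\cite{CSWZ} reach the full exponent $\min\{\alpha,m\}$. They require $\mu$ to avoid Schubert hypersurfaces locally, at most points and scales, which is stronger than He's assumption. For $2\le m\le n-2$ we know of no earlier linear gain, even under He's assumption.

\subsection{Ergodic motivation}
The families of subspaces that arise in effective equidistribution often lie inside a Schubert hypersurface; see B\'enard and He~\cite{BH} for examples and Lin~\cite{Lin} for related work on unipotent flows. For this reason B\'enard and He proved a subcritical projection theorem, with a small loss in place of a gain, under optimal non-concentration assumptions. Their proof uses effective Brascamp--Lieb inequalities~\cite{BH2} and follows an idea of Gan~\cite{Gan}. They leave open the corresponding general supercritical theorem \cite[\S1.2]{BH}. Theorem~\ref{thm:main} provides it.

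\subsection{Strategy of the proof}
We take a sequence of counterexamples and study one typical point of $A$ through its Kolmogorov complexity, a language brought to projection theory by Lutz and Stull~\cite{LS}. Kaufman's argument~\cite{Kau} handles the scales where $A$ branches little. At almost every other scale we zoom in, so that all complexities become linear functions of the scale. Four steps remain.

First, if the gain is small, then $A$ is not concentrated on any affine subspace (Lemma~\ref{lm:slices}). This is the only place where pencils with $\dim W>1$ are needed. We freeze directions on short ranges of scales, as in Guth's proof of the multilinear Kakeya inequality~\cite{Guth}. We then use a Harder--Narasimhan type filtration, akin to the critical subspaces of~\cite{BCCT}.

Second, inside a thin tube $A$ looks like a product $P\times Q$, and $P+TQ$ is no larger than $P$ for many matrices $T$ (Proposition~\ref{pr:regular}). We learned this product structure from~\cite{OS,OS2}.

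Third, the matrices $T$ may be rectangular or singular. An induction on the dimension reduces to square matrices with well-conditioned differences (Lemma~\ref{lm:reduce}).

Fourth, we prove a Kneser type inequality for such matrices (Lemma~\ref{lm:kneser}), which is the source of the linear gain. In the spirit of Hamidoune~\cite{Ham} and Petridis~\cite{Pet}, we pass to a minimizer and show that it has many endomorphisms. A variant of the gap argument of Guth, Katz and Zahl~\cite{GKZ} shows that the minimizer then fills the space (Lemma~\ref{lm:gap}).

No earlier sum-product or projection theorem is assumed.

\section{Preliminaries}

\subsection{Notation and basic definitions}
Until the end of \S\ref{ss:end}, the scale $\delta$ is a sequence $\delta_j\to0$. Sets, points, subspaces and maps are sequences too, and the index $j$ is omitted. Limits are taken along a fixed non-principal ultrafilter. Exponents such as $a,s,u$ are ordinary real numbers. We write $X\lessapprox Y$ for $X\le\delta^{-o(1)}Y$, and $X\approx Y$ if the reverse also holds. \emph{Few} means $\lessapprox1$. An estimate valid for every sequence of choices is uniform in the choice, since one may take the worst choice at each index.

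We often use the following \emph{diagonal principle}. Suppose that for each $i$ we have a system of objects, with its own scale, and that countably many asymptotic inequalities hold with errors in the exponents that tend to $0$ as $i\to\infty$. At the index $j$, use the $i(j)$-th system, where $i(j)\to\infty$ slowly enough. In the resulting system the inequalities hold without error.

A \emph{window} is an interval $I=[u,v]\subset[0,1]$ with $u<v$. It stands for the scales between $\delta^u$ and $\delta^v$. All our quantities depend continuously on $u$ and $v$, so rational windows suffice in the diagonal principle.

A set is \emph{bounded} if it lies in a ball $\Ball(0,R)$ with $R\lessapprox1$, and a linear map is bounded if its norm is $\lessapprox1$. For a bounded set $S$ we denote by $S^{(\delta)}$ its $\delta$-neighborhood, and we put
\[
\dd(S)=\lim\frac{\log\NC_\delta(S)}{\log(1/\delta)} .
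\]
A subset $S'\subset S$ is \emph{large} if $\dd(S')=\dd(S)$. We say that $S$ is \emph{$s$-rich} if $\NC_{\delta^u}(S)\gtrapprox\delta^{-su}$ for all $u\in[0,1]$. For $s>0$ such a set has diameter $\approx1$.

\begin{lemm}\label{lm:rich}
If $\dd(S)>s>0$, then there are $c\in[0,1)$, $S'\subset S$ and $x\in S'$ such that $\delta^{-c}(S'-x)$ is bounded and $s$-rich at the scale $\delta^{1-c}$.
\end{lemm}

\begin{proof}
We may take $S$ to be $\delta$-separated. Choose a ball of radius $\rho\in[\delta,1]$ whose intersection $S'$ with $S$ maximizes $|S'|\rho^{-s}$. The maximum is $\gtrapprox\delta^{-\dd(S)}$, while $|S'|\ll(\rho/\delta)^{O(1)}$. Hence $\rho\approx\delta^c$ with $c<1$. By maximality, a ball of radius $t\rho\in[\delta,\rho]$ contains at most $t^s|S'|$ points of $S'$.
\end{proof}

\subsection{Additive combinatorial tools}
In this paper a \emph{group} is a bounded compact symmetric subset $G\ni0$ of a Euclidean space with $\dd(G+G)=\dd(G)$. Put $G^+=G^{(\delta)}+G^{(\delta)}$. We recall two facts from~\cite{TV}. By the Pl\"unnecke--Ruzsa inequality, every fixed iterated sumset of $G$ has dimension $\dd(G)$. By Ruzsa's covering lemma, a bounded set $S$ is covered by $\lessapprox\delta^{\dd(G)-\dd(S+G)}$ translates of $G^+$.

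Write $S\prec G$ if $\dd(S+G)=\dd(G)$, or equivalently if few translates of $G^+$ cover $S$. This relation is transitive, and $S,S'\prec G$ implies $S\pm S'\prec G$. Sums of groups and their images under bounded linear maps are groups. Intersections are handled by the next lemma.

\begin{lemm}\label{lm:groups}
Let $G,H$ be groups and $L$ a bounded linear map from the ambient space of $G$ to that of $H$. Put $e=\dd(LG+H)-\dd(H)$ and
\[
F=G\wedge L^{-1}H:=\{g\in G^+\mid Lg\in H^+\}.
\]
\begin{enumerate}
\item $F$ is a group and $\dd(F)=\dd(G)-e$. A uniform random point of $G^+$ lies in $F$ with probability $\approx\delta^e$.
\item If $S\prec G$ and $LS\prec H$, then $S\prec F$.
\item If $S\prec G$ and $\dd(S)=\dd(G)$, then few translates of $S^{(\delta)}$ cover $G^+$.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $X\subset G^{(\delta)}$ be maximal such that the sets $Lx+H^{(\delta)}$, $x\in X$, are disjoint. Then $G^{(\delta)}\subset X+F$ and $|X|\approx\delta^{-e}$. This gives the lower bounds for the volume and the dimension of $F$.

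Let $S$ be as in (ii). A translate of $H^{(\delta)}-LS^{(\delta)}$ contains few disjoint translates of $H^{(\delta)}$. So each point belongs to few of the sets $x+S^{(\delta)}$, $x\in X$. Their union has dimension at most $\dd(G)$, whence $\dd(S)\le\dd(G)-e$. Applying this bound to $F+F$ and to $S+F$ proves (i) and (ii).

For (iii), translate $S^{(\delta)}$ by a uniform random point of $G^+-S^{(\delta)}$. Each point of $G^+$ is covered with probability $\gtrapprox1$. So few independent translates cover a $\delta$-net of $G^+$, which suffices.
\end{proof}

For a subspace $W$ we put $G\wedge W=G\wedge\pi_{W^\perp}^{-1}\{0\}$ and regard it, after projection, as a group in $W$. Thus $\dd(G)=\dd(G\wedge W)+\dd(\pi_{W^\perp}G)$.

For a window $I=[u,v]$ we put $G_I=\delta^{-u}(G\wedge\mathrm{id}^{-1}\Ball(0,\delta^u))$. This is a group \emph{at the scale $\delta^{|I|}$}, and $\dd$ and $\prec$ refer to that scale when applied to it. A window of $G_I$ is, up to $\prec$ in both directions, a window of $G$. Define the Lipschitz function $\phi_G$ by $\NC_{\delta^u}(G)\approx\delta^{-\phi_G(u)}$. Lemma~\ref{lm:groups}(i) at the scale $\delta^v$ gives
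\begin{equation}\label{eq:additive}
|I|\,\dd(G_I)=\phi_G(v)-\phi_G(u).
\end{equation}
To \emph{zoom at $u$} is to apply the diagonal principle to the groups $G_I$ along windows $I\ni u$ shrinking to $u$. If $\phi_G'(u)$ exists, every window of the new group has dimension $\phi_G'(u)$.

Let $\Hom(G,H)$ be the set of bounded linear maps $L$ with $LG\prec H$. Such maps can be added, composed, and perturbed by $\lessapprox\delta$. If $L\in\Hom(G,H)$ has a bounded inverse and $\dd(G)=\dd(H)$, then $L^{-1}\in\Hom(H,G)$. Lemma~\ref{lm:groups}(ii) shows that, when $I$ and $I+c$ are windows,
\begin{equation}\label{eq:shift}
L\in\Hom(G,H),\ \|L\|\lessapprox\delta^c\quad\Longrightarrow\quad\delta^{-c}L\in\Hom(G_I,H_{I+c}).
\end{equation}

Finally we need the asymmetric Balog--Szemer\'edi--Gowers theorem. The form below follows from \cite[Theorem 2.35]{TV} by letting the auxiliary parameter there tend to $0$ slowly and choosing $t$ by pigeonholing.

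\begin{thm}\label{thm:BSG}
Let $P,S$ be subsets of $\delta\Z^m$ of cardinality at most $\delta^{-O(1)}$. Assume that $p+v=p'+v'$ has $\gtrapprox|P||S|^2$ solutions with $p,p'\in P$ and $v,v'\in S$. Then there are a finite symmetric set $H$ and points $t,t'$ with
\[
|H+H|\lessapprox|H|,\qquad|P\cap(t+H)|\gtrapprox|H|,\qquad|S\cap(t'+H)|\gtrapprox|S|.
\]
\end{thm}

\subsection{Kolmogorov complexity}
Let $K$ denote prefix complexity~\cite{LV}, with logarithms in base $2$. We fix a string $\omega$ of arbitrary length which is part of every condition. For strings $p,q$ of length $(\log\frac1\delta)^{O(1)}$ we put $\K(p\mid q)=\lim K(p\mid q,\omega)/\log\frac1\delta$. We use three facts.

\begin{enumerate}[label=(K\arabic*)]
\item The chain rule holds: $\K(p,p'\mid q)=\K(p\mid q)+\K(p'\mid p,q)$.
\item At most $2^t$ strings $p$ have $K(p\mid q,\omega)\le t$. Conversely, if $p$ lies in a set $S$ that can be enumerated from $q$, $\omega$ and $o(\log\frac1\delta)$ further bits, then $|S|\gtrapprox\delta^{-\K(p\mid q)}$. Sets defined by \emph{upper} bounds on complexities are enumerable.
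\item Let $\mu,\nu$ be finitely supported probability measures on strings, with $\mu$ computable from $\omega$. Suppose that $\nu(p)\lessapprox\mu(p)$ with $\nu$-probability $1-o(1)$. Then for any string $x$ we have $\K(x\mid p)=\K(x)$ for all $p$ in a set of $\nu$-measure $1-o(1)$.
\end{enumerate}

To see (K3), note that $K(p\mid\omega)\le-\log\mu(p)+O(1)$. By Kraft's inequality, $K(p\mid x,\omega)\ge-\log\nu(p)-\log\log\frac1\delta$ with $\nu$-probability $1-o(1)$. Hence $\K(p\mid x)=\K(p)$, and (K1) concludes.

We will sometimes speak of the set of all points obeying the same upper bounds as a given point. The bounds are then meant at each index, with a single additive error $o(\log\frac1\delta)$ which is valid for the given point.

\section{Technical lemmata}

The aim of this section is the following sum-product estimate. It makes no assumption of invertibility or irreducibility on the matrices.

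\begin{prop}\label{pr:SP}
Let $A\subset\R^m$ and $B\subset\R^k$ be groups, and let $n=m+k$. Let $0<a\le1$ and $\theta\ge0$. Assume that for all windows $I$ and all subspaces $W$ of the relevant space,
\begin{equation}\label{eq:bal}
\dd(A_I\wedge W)\le a\dim W+\theta,\qquad\dd(\pi_WB_I)\ge a\dim W-\theta.
\end{equation}
If $\Hom(B,A)$ contains a set $\TC$ with $\dd(\TC)\ge\kappa>0$, then
\[
\theta\ge\min\Bigl\{\frac a{2^n},\frac{\kappa(1-a)}{n6^n}\Bigr\}.
\]
\end{prop}

Call a group $B$ \emph{$\tau$-thick} if $\dd(\pi_WB_I)\ge\tau$ for all lines $W$ and all windows $I$. Call a bounded set $\TC\subset\End(\R^d)$ \emph{well-conditioned} if every $L\in\TC-\TC$ with $\|L\|\approx\delta^c$, $c<1$, is invertible with $\|L^{-1}\|\lessapprox\delta^{-c}$. Richness and well-conditioning persist at coarser scales. Well-conditioning also survives the operation of Lemma~\ref{lm:rich}.

\subsection{Groups with many endomorphisms}

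\begin{lemm}\label{lm:gap}
Let $B\subset\R^d$ be a $\tau$-thick group, $\tau>0$, with $\dd(B_I)=b$ for every window $I$. If $\Hom(B,B)$ contains a well-conditioned set $\TC$ with $\dd(\TC)>0$, then $b=d$.
\end{lemm}

The idea is that a set of endomorphisms keeps growing until its quotients approximate all real scalars.

\begin{proof}
By Lemma~\ref{lm:rich} and \eqref{eq:shift}, some $\Hom(B_{[0,1-c]},B_{[c,1]})$ contains a well-conditioned $s$-rich set with $s>0$. One of its differences $L_0$ has norm $\approx1$, hence a bounded inverse. The two groups have equal dimension, so we may compose with $L_0^{-1}$. After renaming, we may thus assume that $\TC$ itself is $s$-rich.

Let $\RC_p=\Hom(B_{[0,p]},B_{[0,p]})$. This ring grows as $p$ decreases. It contains $2$, hence $\frac12$. Fix $\gamma>0$ with $(3d^2/s+4)\gamma<1$, and a $\delta^\gamma$-separated set $\TC_0\subset\TC$ with $|\TC_0|\gtrapprox\delta^{-s\gamma}$. Let $L\ne0$ belong to $\TC_0-\TC_0$. For $p>\gamma$ we claim that
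\begin{equation}\label{eq:div}
M\in\RC_p,\ \|L^{-1}M\|\le2\quad\Longrightarrow\quad L^{-1}M\in\RC_{p-\gamma}.
\end{equation}
Indeed, $\|L\|\approx\delta^c$ with $c\le\gamma$. By \eqref{eq:shift}, both $\delta^{-c}L$ and $\delta^{-c}M$ lie in $\Hom(B_{[0,p-c]},B_{[c,p]})$. The first map has a bounded inverse and the two groups have equal dimension, which gives \eqref{eq:div}.

Starting from $X_0=\{0\}$, we construct bounded $\delta^{3\gamma}$-separated sets $X_i\subset\RC_{1-i\gamma}$ with $|X_i|=|\TC_0|^i$. Given $X_i$, let $\Xi$ be the set of all quotients $L^{-1}M$ of norm at most $2$ with $0\ne L\in\TC_0-\TC_0$ and $M\in X_i-X_i$. Then $0\in\Xi\subset\RC_{1-(i+1)\gamma}$. Identify reals with scalar matrices, and let $t\in[0,1]$ maximize $\rho=\operatorname{dist}(t,\Xi)\le1$. If $\rho\le\delta^\gamma$ we stop.

Otherwise write $t=(t'+e)/2$ with $t'\in[0,1]$ and $e\in\{0,1\}$. Choose $\xi'\in\Xi$ within $\rho$ of $t'$ and put $\xi=(\xi'+e)/2$. Then $\xi\in\RC_{1-(i+1)\gamma}$ and $\|\xi-t\|\le\rho/2$. So $\xi$ is at distance at least $\rho/2$ from every quotient $L^{-1}M$, including those of norm greater than $2$. Therefore
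\[
\|L\xi-M\|\ge\|L^{-1}\|^{-1}\rho/2\gtrapprox\delta^{2\gamma},
\]
and $X_{i+1}=X_i+\TC_0\xi$ has the required properties.

Since $|X_i|\lessapprox\delta^{-3\gamma d^2}$, we stop at some $i\le3d^2/s$. Then every $t\in[0,1]$ is within $\delta^\gamma$ of $\Xi\subset\RC_\gamma$, so $[0,1]\subset\RC_\gamma$.

Let $G=B_{[0,\gamma]}$, at its own scale. By Lemma~\ref{lm:groups}(i) and Fubini's theorem, there is a large set $Y\subset G^+$ such that $\{t\in[0,1]\mid ty\in G^+\}$ has measure $\gtrapprox1$ for each $y\in Y$. By Lemma~\ref{lm:groups}(iii) and thickness, $Y$ has a point at distance $\approx1$ from any given hyperplane. So we can choose $y_1,\dots,y_d\in Y$ successively with $|\det(y_1,\dots,y_d)|\approx1$. The sums $\sum t_ly_l$ show that the $d$-fold sumset of $G^+$ has volume $\gtrapprox1$. Hence $b=\dd(G)=d$.
\end{proof}

\subsection{A Kneser type inequality}

\begin{lemm}\label{lm:kneser}
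Let $s,\tau>0$. Let $B\prec A$ be groups in $\R^d$, where $B$ is $\tau$-thick. Let $\TC\subset\Hom(B,A)$ be $s$-rich and well-conditioned. Then
\[
\dd(A)-\dd(B)\ge\frac s{2d^2}\bigl(d-\dd(B)\bigr).
\]
\end{lemm}

\begin{proof}
Put $\lambda=s/(2d^2)$ and $J(A,B)=\dd(A)-\dd(B)-\lambda(d-\dd(B))$. Consider all triples $(A,B,\TC)$, at all scales, that satisfy the hypotheses with the given $d,s,\tau$. By the diagonal principle one of them minimizes $J$. Suppose that the minimum is negative.

Each $(A_I,B_I,\TC)$ is a competitor. By \eqref{eq:additive}, $J(A,B)$ is the weighted average of $J(A_I,B_I)$ over any partition into windows. So every window is a minimizer. After zooming, we may assume that $\dd(B_I)=b$ for all $I$. Since $J<0$ we have $b<d$. We will contradict Lemma~\ref{lm:gap}. We may take $\TC$ to be $\delta$-separated.

Fix $N$ and bounded vectors $y_1,\dots,y_N\in\R^d$. For $G\in\{A,B\}$ let $Z_0^G$ be the unit ball of $\End(\R^d)$, and let $Z_i^G=Z_{i-1}^G\wedge e_i^{-1}G$, where $e_i(\xi)=\xi y_i$. By Lemma~\ref{lm:groups}(ii), a bounded set $S$ satisfies
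\[
S\prec Z_i^G\quad\Longleftrightarrow\quad Sy_l\prec G\ \text{ for all }l\le i.
\]
In particular $Z_i^B\prec Z_i^A$, and $TZ_i^B\prec Z_i^A$ for $T\in\TC$. It follows that
\[
(A+Z_{i-1}^Ay_i,\ B+Z_{i-1}^By_i,\ \TC)
\]
is a competitor. By Lemma~\ref{lm:groups}(i),
\[
g_i^G:=\dd(G+Z_{i-1}^Gy_i)-\dd(G)=\dd(Z_{i-1}^G)-\dd(Z_i^G).
\]
Minimality of $J$ says that $g_i^B-g_i^A\le\lambda g_i^B$. Summing over $i$, we get
\begin{equation}\label{eq:index}
\dd(Z_N^A)-\dd(Z_N^B)\le\lambda d^2=s/2.
\end{equation}
The point is that this bound does not depend on $N$.

Now draw $y_1,\dots,y_N$ independently and uniformly from $B^+$. For each $T\in\TC$ we have $\PP[Ty_l\in A^+\text{ for all }l]\gtrapprox1$. So with probability $\gtrapprox1$ the set $\TC'$ of such $T$ is large in $\TC$. Call $L\in\TC-\TC$ \emph{bad} if $\PP[Ly_1\in B^+]\le\delta^{3d^2/N}$. As $|\TC-\TC|\lessapprox\delta^{-2d^2}$, the probability that some bad $L$ maps all the $y_l$ into $B^+$ is $\lessapprox\delta^{d^2}$. Fix an outcome for which $\TC'$ is large and no bad $L$ does so.

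We have $\TC'\prec Z_N^A$. By \eqref{eq:index} and the covering lemma, some translate of $(Z_N^B)^+$ contains a subset $\TC''\subset\TC'$ with $\dd(\TC'')\ge s/2$. By Lemma~\ref{lm:groups}(iii) we may pass to a large subset of $\TC''$ and assume that each $\TC''y_l$ lies in one translate of $B^{(\delta)}$. Fix $T_0\in\TC''$. Then no $L\in\TC''-T_0$ is bad. By Lemma~\ref{lm:groups}(i), all these $L$ satisfy $\dd(LB+B)\le b+3d^2/N$.

Letting $N\to\infty$ by the diagonal principle, we find a well-conditioned subset of $\Hom(B,B)$ of dimension at least $s/2$. Lemma~\ref{lm:gap} gives $b=d$, a contradiction.
\end{proof}

\subsection{Reduction to well-conditioned matrices}
Keep $a$ fixed. A \emph{$(\theta,s)$-triple} consists of groups $A\subset\R^m$ and $B\subset\R^k$ satisfying \eqref{eq:bal}, with $m,k\ge1$, and of an $s$-rich set $\TC\subset\Hom(B,A)$, with $s>0$. If we only know that $\dd(\TC)>s$, then Lemma~\ref{lm:rich} and \eqref{eq:shift} give a $(\theta,s)$-triple with groups $A_{[c,1]}$ and $B_{[0,1-c]}$.

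\begin{lemm}\label{lm:reduce}
Let $(A,B,\TC)$ be a $(\theta,s)$-triple. Either $m=k$ and $\TC$ is well-conditioned, or there is a $(2\theta,s/3)$-triple with a smaller value of $m+k$.
\end{lemm}

\begin{proof}
Suppose that the first alternative fails. Then some $L\in\TC-\TC$ has norm $\approx\delta^c$ with $c<1$, and the number $r\ge1$ of its singular values that are $\approx\delta^c$ is less than $\max(m,k)$. For small $w>0$, the map $\delta^{-c}L$ is within $\delta^w$ of a map of rank $r$ whose nonzero singular values are $\approx1$. Let $U$ and $E$ be the kernel and the image of that map. By \eqref{eq:shift} and \eqref{eq:bal},
\begin{equation}\label{eq:rank}
ar-\theta\le\dd(\pi_{U^\perp}B_{[0,w]})\le\dd(A_{[c,c+w]}\wedge E)\le ar+\theta.
\end{equation}

\emph{Case $r<k$.} Replace $A$ and $B$ by their windows $[0,w]$ and put $B'=B\wedge U$. By \eqref{eq:rank}, $\dd(B)-\dd(B')\le ar+\theta$. Zoom $A$, $B$ and $B'$ at a point where $\phi_B'-\phi_{B'}'\le ar+\theta$. We still have a $(\theta,s)$-triple, and now a group $B'\prec B$ in $U$ with $\dd(B_I)-\dd(B'_I)\le ar+\theta$ for all $I$. For $W\subset U$ the covering lemma gives
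\[
\dd(\pi_WB'_I)\ge\dd(\pi_{W+U^\perp}B_I)-(ar+\theta)\ge a\dim W-2\theta.
\]
So $(A,B')$ satisfies \eqref{eq:bal} with $2\theta$. So does $(A,\pi_{U^\perp}B)$, because $\pi_{U^\perp}(B_I)\prec(\pi_{U^\perp}B)_I$.

If $\dd(\TC|_U)\ge s/2$, we use $\TC|_U\subset\Hom(B',A)$. Otherwise $\TC$ has a subset of dimension at least $s/2$ whose elements agree on $U$ up to $O(\delta)$. Subtracting one of them gives a subset of $\Hom(\pi_{U^\perp}B,A)$ of dimension at least $s/2$. In both situations we conclude by the remark before the lemma.

\emph{Case $r<m$.} Replace $A$ and $B$ by their windows $[c,c+w]$ and put $A'=\pi_{E^\perp}A$. By \eqref{eq:rank}, $\dd(A)-\dd(A')\ge ar-\theta$. After zooming at a suitable point, we have $\pi_{E^\perp}A\prec A'$ and $\dd(A_I)-\dd(A'_I)\ge ar-\theta$ for all $I$. For $W\subset E^\perp$,
\begin{align*}
\dd(A'_I\wedge W)&\le\dd(A'_I)-\dd(\pi_{(W+E)^\perp}A_I)\\
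&=\dd(A'_I)-\dd(A_I)+\dd(A_I\wedge(W+E))\le a\dim W+2\theta.
\end{align*}
So $(A',B)$ satisfies \eqref{eq:bal} with $2\theta$. So does $(A\wedge E,B)$, because $A\wedge E\prec A$. As before, either $\pi_{E^\perp}\TC\subset\Hom(B,A')$ has dimension at least $s/2$, or taking differences gives a subset of $\Hom(B,A\wedge E)$ of dimension at least $s/2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:SP}]
Assume that $\theta<2^{-n}a$. We start from a $(\theta,\kappa/3)$-triple and apply Lemma~\ref{lm:reduce} at most $n-2$ times. This gives a $(\theta',s)$-triple in $\R^d$, $d\le n/2$, with $\TC$ well-conditioned, $\theta'=2^{n-2}\theta<a$ and $s=3^{1-n}\kappa$.

Take $L\in\TC-\TC$ of norm $\approx1$. Lemma~\ref{lm:kneser} applies to $(L^{-1}A,B,L^{-1}\TC)$ with $\tau=a-\theta'$. As $ad-\theta'\le\dd(B)\le\dd(A)\le ad+\theta'$, we get
\[
2\theta'\ge\frac s{2d^2}\bigl(d(1-a)-\theta'\bigr).
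\]
Since $s\le d^2$, it follows that $\theta'\ge s(1-a)/(5d)$. This implies the claim.
\end{proof}

\subsection{From sets to groups}

\begin{lemm}\label{lm:togroups}
Let $P\subset\delta\Z^m$ and $Q\subset\delta\Z^k$ be bounded, and let $\TC$ be a bounded $\delta$-separated set of linear maps $\R^k\to\R^m$. Assume that for each $T\in\TC$ there is a large $\Gamma_T\subset P\times Q$ with
\[
\dd(\{p+Tq\mid(p,q)\in\Gamma_T\})\le\dd(P).
\]
Then there are groups $A$ and $B$ such that few translates of $P^{(\delta)}$ cover $A^+$, a translate of $B$ contains a large subset of $Q$, and $\Hom(B,A)$ contains a large subset of $\TC$.
\end{lemm}

\begin{proof}
Draw $T\in\TC$, $p\in P$ and $q,q'\in Q$ uniformly and independently. Let $v=[Tq]-[Tq']$, where brackets denote rounding to $\delta\Z^m$. The Cauchy--Schwarz inequality gives $\PP[p+v\in P]\gtrapprox1$. By dyadic pigeonholing there is a set $S$ of values of $v$, all equally likely up to a factor $2$, with $\PP[v\in S,\ p+v\in P]\gtrapprox1$. Thus $\PP[v\in S]\gtrapprox1$, and $\gtrapprox|P||S|$ pairs in $P\times S$ have their sum in $P$. By Cauchy--Schwarz again, Theorem~\ref{thm:BSG} applies.

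Put $P'=P\cap(t+H)$ and $A=P'-P'$. By the Pl\"unnecke--Ruzsa inequality $A$ is a group with $\dd(A)=\dd(P')$. Lemma~\ref{lm:groups}(iii) gives the first assertion. By the covering lemma few translates of $A$ cover $H$, so $v$ lies in one fixed translate of $A$ with probability $\gtrapprox1$. Condition on $T$ and $q'$ and apply Cauchy--Schwarz in $q$. We get $\PP[T(q-q'')\in A^+]\gtrapprox1$ for an independent copy $q''$ of $q$. Hence there are $q_0\in Q$ and a large set $Y\subset Q-q_0$ such that $\PP_T[Ty\in A^+]\gtrapprox1$ for every $y\in Y$.

Among the groups that contain a large subset of $Y$, choose $B$ of minimal dimension. It exists by the diagonal principle. For a large set of $T\in\TC$, the set $\{y\in B\cap Y\mid Ty\in A^+\}$ is large in $Y$. It is contained in the group $B\wedge T^{-1}A$, which therefore has dimension $\dd(B)$. By Lemma~\ref{lm:groups}(i), $T\in\Hom(B,A)$.
\end{proof}

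\section{Proof of the main result}

From now on $k=n-m$.

\subsection{Complexity along a subspace}
For a point $x$ of norm $O(1)$, let $x_u$ be the corner of the dyadic cube of side $\asymp\delta^u$ that contains $x$. For a subspace $W$, let $W_u$ be the same approximation of the matrix $\pi_W$. Fix $x\in\R^n$, and for a window $I=[u,v]$ put
\[
\phi(u)=\K(x_u),\qquad h_I(W)=\K\bigl(x_v\bigm|x_u,\ W_{|I|},\ (\pi_{W^\perp}(x-x_u))_v\bigr).
\]
So $h_I(W)$ is the information that $x$ carries in the window $I$ once the plane $x+W$ is known. These quantities are Lipschitz in $u$ and $v$. We have $h_I(W)\le|I|\dim W$ and $h_I(W)\le h_I(\R^n)=\phi(v)-\phi(u)$. By the chain rule,
\begin{equation}\label{eq:subadd}
h_{[u,w]}(W)\le h_{[u,v]}(W)+h_{[v,w]}(W).
\end{equation}

We will consider a finitely supported probability measure $\nu$ on $\Gr(\R^n,m)$. Its atoms are rational subspaces described by $(\log\frac1\delta)^{O(1)}$ bits. We assume that $\nu\lessapprox\mu$ for some probability measure $\mu$ computable from $\omega$, and that
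\begin{equation}\label{eq:nu}
\nu(\PC(W,\rho))\lessapprox\rho^\kappa\qquad(\rho\ge\delta,\ 0<\dim W<n).
\end{equation}
We call $(x,\nu)$ \emph{regular with parameters $a,\beta$} if, in addition,
\[
\phi(u)=nau\quad\text{and}\quad h_I(V^\perp)=\beta|I|
\]
for all $u$, all $I$ and all $V\in\operatorname{supp}\nu$. In that case we put $\eta=ka-\beta$. This is the gain of the projections over the exponent $ma$.

\subsection{Non-concentration property for slices}

\begin{lemm}\label{lm:slices}
If $(x,\nu)$ is regular, then $\eta\ge0$ and
\[
h_J(W)\le(a+n\eta)|J|\dim W
\]
for every window $J$ and every subspace $W$.
\end{lemm}

Note that $W$ is allowed to depend on $x$ in any way.

\begin{proof}
Split $J$ into $2^N$ windows $I$ of equal length $w$, and put
\[
\sigma(W)=\frac1{|J|}\lim_{N\to\infty}\sum_Ih_I(W).
\]
By \eqref{eq:subadd} the limit exists and $h_J(W)\le|J|\sigma(W)$. We have $\sigma(W)\le\dim W$ and $\sigma(W)\le\sigma(\R^n)=na$. Also $\sigma(V^\perp)=\beta$ for $V\in\operatorname{supp}\nu$.

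\emph{Step 1.} Adding a string $\zeta$ with $\K(\zeta)=O(w)$ to all the conditions changes $\sum_Ih_I(W)$ by $O(w)$. Indeed, by (K1) the term $I=[u,v]$ drops by at most $\K(\zeta\mid x_u,W_w)-\K(\zeta\mid x_v,W_w)$, and these bounds telescope.

\emph{Step 2.} For any subspaces $U,W$ there are $c>0$ and a subspace $\widetilde W$ within $O(\delta^c)$ of $W$ such that
\begin{equation}\label{eq:supermod}
\sigma(U)+\sigma(W)\le\sigma(U\cap\widetilde W)+\sigma(U+\widetilde W).
\end{equation}
Choose $c>0$ so that each principal angle between $U$ and $W$ is either $\le\delta^c$ or $\approx1$. Let $\widetilde W$ be obtained from $W$ by closing the angles of the first kind. Then $h_I(\widetilde W)=h_I(W)$ for $|I|<c$, so $\sigma(\widetilde W)=\sigma(W)$.

By Step 1 we may condition on all four subspaces $U$, $\widetilde W$, $U\cap\widetilde W$, $U+\widetilde W$ at precision $\delta^w$. In a window $[u,v]$, consider the images of $x-x_u$ modulo these subspaces, at precision $\delta^v$. Up to $o(\log\frac1\delta)$ bits, the first two images together determine the third, and each of them determines the fourth. By (K1), the complexities of the last two images add up to at most those of the first two. Each $h_I$ is the complexity of $x_v$ minus that of the image. Summing over $I$ and letting $N\to\infty$ gives \eqref{eq:supermod}.

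\emph{Step 3.} Let $\sigma_i=\sup\{\sigma(W)\mid\dim W=i\}$ and $\psi(\lambda)=\max_i(\sigma_i-\lambda i)$. For all but finitely many $\lambda$ the maximum is attained at a single $i(\lambda)=-\psi'(\lambda)$. This function is nonincreasing, and
\[
\int_0^1i(\lambda)\,d\lambda=\psi(0)-\psi(1)=na.
\]
Fix $\tau>0$ and subspaces $W^i$ of dimension $i$ with $\sigma(W^i)>\sigma_i-\tau$. By \eqref{eq:nu} there are $\rho\approx1$ and $V\in\operatorname{supp}\nu$ with $V\notin\PC(W^i,\rho)$ for $0<i<n$. Define $i_V(\lambda)$ like $i(\lambda)$, using only subspaces of $V^\perp$. Then $\int_0^1i_V\ge\sigma(V^\perp)=\beta$.

For $\lambda$ outside a set of measure $O(\tau)$, both functions are defined and $\sigma_i-\lambda i<\psi(\lambda)-2\tau$ for all $i\ne i(\lambda)$. Fix such a $\lambda$. Write $f=\sigma-\lambda\dim$ and $W=W^{i(\lambda)}$. Take $U\subset V^\perp$ of dimension $i_V(\lambda)$ which maximizes $f$ among subspaces of $V^\perp$ up to an error $\tau$. By \eqref{eq:supermod},
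\[
f(U+\widetilde W)\ge f(W)+f(U)-f(U\cap\widetilde W)\ge\psi(\lambda)-2\tau.
\]
So $\dim(U+\widetilde W)=i(\lambda)$, that is, $U\subset\widetilde W$. Hence $\pi_V$ has norm $O(\delta^c)$ on a subspace of $W$ of dimension $i_V(\lambda)$. When $0<i(\lambda)<n$, the choice of $V$ then forces $i(\lambda)-i_V(\lambda)>\frac mni(\lambda)$. In all cases we obtain
\[
i_V(\lambda)\le\frac kn\,i(\lambda)-\frac1n\mathbf 1_{0<i(\lambda)<n}.
\]
Integrate and let $\tau\to0$. We find that $\{\lambda\in[0,1]\mid0<i(\lambda)<n\}$ has measure at most $n\eta$. In particular $\eta\ge0$. The set where $i(\lambda)=n$ has measure at most $a$. So $\psi(\lambda)=0$ for $\lambda\ge a+n\eta$, which means that $\sigma(W)\le(a+n\eta)\dim W$ for all $W$.
\end{proof}

\subsection{The regular case}

\begin{prop}\label{pr:regular}
If $(x,\nu)$ is regular and $na\ge\kappa$, then $\eta\ge\dfrac{\kappa(1-a)}{2n^36^n}$.
\end{prop}

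\begin{proof}
Put $a'=a+n\eta$, $\theta=2n^2\eta$ and $\gamma=na-\beta$.

\emph{Step 1: nearby directions.} Let $V$ have law $\nu$. The subspaces with a given value of $V_1$ lie in $\PC(W,O(\delta))$, where $W$ is a line orthogonal to one of them. So the Shannon entropy of $V_1$ is at least $\kappa$, in units of $\log\frac1\delta$ and in the limit. The entropy of $V_u$ is $O(u)$. By telescoping there is $c\in\{\frac12,\frac14,\dots\}$ such that the entropy of $V_{2c}$ given $V_c$ is at least $\kappa c$. We may assume that $\Delta=\delta^c$ is a power of $2$.

Draw $V'$ from $\nu$, and then $V$ from $\nu$ conditioned on the cell $C=\{V\mid V_c=V'_c\}$. With probability $1-o(1)$ we have $\nu(C)\ge\mu(C)/\log\frac1\delta$, and then
\[
\nu(V)\nu(V')/\nu(C)\lessapprox\mu(V)\mu(V')/\mu(C).
\]
By (K3), with probability $1-o(1)$,
\begin{equation}\label{eq:indep}
\K(x_1\mid V,V')=\K(x_1).
\end{equation}
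An event of probability $o(1)$ contributes $o(1)$ to the entropy. So we can fix $V'$ such that the set $\Theta$ of all $V\in C\cap\operatorname{supp}\nu$ satisfying \eqref{eq:indep} takes $\gtrapprox\Delta^{-\kappa}$ values of $V_{2c}$.

From now on $V'$ is part of every condition. We use orthonormal coordinates $x=(y,z)\in V'\times V'^\perp=\R^m\times\R^k$. For $V\in\Theta$, the space $V^\perp$ is the kernel of $(y,z)\mapsto y+\Delta Tz$ for a matrix $T$ of norm $O(1)$. Among these matrices we choose a $\Delta$-separated set $\TC$ with $|\TC|\gtrapprox\Delta^{-\kappa}$.

\emph{Step 2: the product structure.} By regularity and \eqref{eq:indep}, for $V\in\Theta$,
\[
\K(x_v\mid x_u)=na(v-u),\qquad\K(y_v\mid x_u)=\K((y+\Delta Tz)_v\mid x_u,V)=\gamma(v-u).
\]
Moreover, conditioning on $V$ does not affect complexities of approximations of $y$ and $z$. The chain rule now gives
\begin{equation}\label{eq:fibre}
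\K(z_v\mid y_v)=\beta v\quad(v\le1),\qquad\K(z_u\mid y_c)=\beta u\quad(u\le c).
\end{equation}
Since $y_c$ and $(y+\Delta Tz)_c$ determine each other up to $O(1)$ bits, it also gives
\begin{equation}\label{eq:product}
\K(y_{2c},z_c\mid y_c,V)=(\gamma+\beta)c,\qquad\K((y+\Delta Tz)_{2c}\mid y_c,V)=\gamma c.
\end{equation}

\emph{Step 3: affine subspaces.} Below, $F$ ranges over the members of a fixed $\delta^2$-net of affine subspaces that pass within $O(\delta^v)$ of the point under consideration. By Lemma~\ref{lm:slices},
\begin{equation}\label{eq:xF}
\K(x_v\mid x_u,F)\le a'(v-u)\dim F.
\end{equation}
Apply this to $\{y_v\}\times F$ and use \eqref{eq:fibre}. For $0\le u<v\le c$ we get
\begin{equation}\label{eq:Q}
\K(z_v\mid z_u,y_c)\le\beta(v-u),\qquad\K(z_v\mid z_u,y_c,F)\le a'(v-u)\dim F.
\end{equation}
We claim that for $c\le u<v\le2c$,
\begin{equation}\label{eq:P}
\K(y_{2c}\mid y_c)\le\gamma c,\qquad\K(y_v\mid y_u,F)\le(a\dim F+\theta)(v-u).
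\end{equation}
The first bound follows from Step 2. For the second, consider the grid points $z'_v$ such that $\K(z'_u\mid y_u)\le\beta u$ and $x'_v=(y_v,z'_v)$ obeys \eqref{eq:xF} for all affine subspaces. They can be enumerated from $y_v$, and $z_v$ is one of them. By (K2) and \eqref{eq:fibre} there are $\gtrapprox\delta^{-\beta v}$ such points. So, given $F$, one of them has $\K(z'_v\mid y_v,F)\ge\beta v$. Using \eqref{eq:xF} for $x'_v$ and $F\times\R^k$, we find
\[
\K(y_v\mid y_u,F)+\beta v\le\K(x'_v\mid y_u,F)\le\beta u+a'(v-u)(\dim F+k).
\]
As $a'(\dim F+k)-\beta\le a\dim F+(n^2+1)\eta$, the claim follows.

\emph{Step 4: conclusion.} Let $P$ be the set of points $\Delta^{-1}(y'_{2c}-y_c)$, where $y'_c=y_c$ and $y'$ obeys the upper bounds \eqref{eq:P}. Let $Q$ be the set of points $z'_c$, where $z'$ obeys \eqref{eq:Q}. We now work at the scale $\Delta$. By (K2), $\dd(P)\le\gamma$ and $\dd(Q)\le\beta$.

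For $T\in\TC$ let $\Gamma_T\subset P\times Q$ consist of the pairs for which $\K((y'+\Delta Tz')_{2c}\mid y_c,V)\le\gamma c$. This set can be enumerated from $(y_c,V)$, and it contains the pair coming from $(y,z)$. By \eqref{eq:product} and (K2), it has $\gtrapprox\Delta^{-\gamma-\beta}$ elements, and its sums $p+Tq$ form a set of dimension at most $\gamma$. Hence $\dd(P)=\gamma$, $\dd(Q)=\beta$, and Lemma~\ref{lm:togroups} provides groups $A$ and $B$.

We check \eqref{eq:bal} for a window $I=[u,v]$. By \eqref{eq:P} and (K2), the part of $P$ in a $\Delta^u$-ball and within $\Delta^v$ of a translate of $W$ is covered by $\lessapprox\Delta^{-(a\dim W+\theta)|I|}$ balls of radius $\Delta^v$. Few translates of $P^{(\Delta)}$ cover $A^+$, so the first half of \eqref{eq:bal} holds.

Let $Q'$ be a large subset of $Q$ inside a translate of $B$. Apply the first bound of \eqref{eq:Q} to the scales above and below $I$. It shows that the part of $Q'$ in some $\Delta^u$-cube meets $\gtrapprox\Delta^{-\beta|I|}$ cubes of side $\Delta^v$. By the second bound, each translate of $W^\perp$ passes near $\lessapprox\Delta^{-a'(k-\dim W)|I|}$ of them. Taking differences, we obtain
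\[
\dd(\pi_WB_I)\ge\beta-a'(k-\dim W)\ge a\dim W-\theta.
\]
So Proposition~\ref{pr:SP} applies. Since $a\ge\kappa/n$, it gives $2n^2\eta\ge\kappa(1-a)/(n6^n)$.
\end{proof}

\subsection{Concluding proof}\label{ss:end}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that the theorem fails for some $\alpha$ and $\kappa$. Take counterexamples with $\epsilon\to0$ and $\delta\to0$.

\emph{Step 1: choice of a point.} The cells $\{V\mid V_1=\text{const}\}$ that contain a subspace violating the conclusion have total mass $\gtrapprox1$. Move the mass of each such cell to a rational subspace within $O(\delta)$, round the weights and normalize. Replace $A$ by the corners of the dyadic $\delta$-cubes that meet it. We obtain a finitely supported rational probability measure $\mu$ satisfying \eqref{eq:nu}. For each of its atoms $V$ there is a large $A_V\subset A$ with
\[
\dd(\pi_VA_V)\le\tfrac mn\alpha+c_n\kappa(n-\alpha).
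\]
Let $\omega$ encode all these data, and put $\alpha'=\dd(A)\ge\alpha$.

The points $x\in A$ with $\mu\{V\mid x\in A_V\}\gtrapprox1$ form a large subset of $A$. Choose one with $\K(x_1)=\alpha'$. By \eqref{eq:ncA} we have $\K(x_1\mid x_u)\le\alpha'-\kappa u$, so
\begin{equation}\label{eq:frost}
\phi(u)\ge\kappa u\qquad(0\le u\le1).
\end{equation}
In particular $\kappa\le n$.

Restrict $\mu$ to those $V$ with $x\in A_V$. By (K3), restrict it further so that $\K(x_1\mid V)=\alpha'$. Then pigeonhole the values of $h_I(V^\perp)$ on a slowly refining grid of windows. After normalizing we get a measure $\nu\lessapprox\mu$ on whose support $h_I:=h_I(V^\perp)$ does not depend on $V$. For $V$ in this support,
\begin{equation}\label{eq:upper}
\alpha'-h_{[0,1]}=\K((\pi_Vx)_1\mid V)\le\tfrac mn\alpha+c_n\kappa(n-\alpha).
\end{equation}

\emph{Step 2: scales with little branching.} Let $O$ be the set of $u$ such that $\phi(v)-\phi(u)<\kappa(v-u)$ for some $v>u$. By \eqref{eq:frost} and the rising sun lemma, $O$ is a disjoint union of open intervals. The closure $I=[u,v]$ of each of them satisfies
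\[
\phi(v)-\phi(u)=\kappa|I|,\qquad\phi(v)-\phi(t)\le\kappa(v-t)\quad(t\in I).
\]
We claim that $h_I=0$. Let $S$ be the set of grid points $x'_v$ with $x'_u=x_u$ and $\K(x'_v\mid x'_t)\le\kappa(v-t)$ for all $t\in I$. It contains $x_v$. By (K2) it has $\lessapprox\delta^{-\kappa(v-t)}$ points at distance $\asymp\delta^t$ from $x_v$. For each of these, \eqref{eq:nu} applied to the line $\R(x'_v-x_v)$ shows that $\|\pi_V(x'_v-x_v)\|\ll\delta^v$ has $\nu$-probability $\lessapprox\delta^{\kappa(v-t)}$. Summing over dyadic distances, we find $V\in\operatorname{supp}\nu$ for which few points of $S$ project within $O(\delta^v)$ of $\pi_Vx$. The claim follows from (K2).

\emph{Step 3: the other scales.} Let $I_N(u)$ be the dyadic interval of length $2^{-N}$ containing $u$. By \eqref{eq:subadd}, the functions $u\mapsto2^Nh_{I_N(u)}$ form a bounded submartingale. They converge almost everywhere to a function $\bar h$, and $h_I\le\int_I\bar h$ for every window $I$.

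Almost every $u\notin O$ is a point of convergence, a Lebesgue point of $\bar h$, and a point where $\phi'(u)=na\ge\kappa$ exists. Fix such a $u$. For $I\subset I_N(u)$ we have $h_I\le\bar h(u)|I|+o(2^{-N})$, with equality for $I=I_N(u)$. By \eqref{eq:subadd}, equality then holds for all $I\subset I_N(u)$.

Let $t$ be the left endpoint of $I_N(u)$. Append $x_t$ to $\omega$, replace $x$ by $\delta^{-t}(x-x_t)$, and replace $\delta$ by $\delta^{2^{-N}}$. Letting $N\to\infty$ by the diagonal principle, we obtain a regular pair with parameters $a$ and $\beta=\bar h(u)$. Proposition~\ref{pr:regular} gives
\[
\bar h(u)\le g(u):=\frac kn\phi'(u)-3c_n\kappa\bigl(n-\phi'(u)\bigr).
\]

\emph{Step 4: summation.} On each component $I$ of $O$ we have
\[
\int_Ig\ge\kappa|I|\Bigl(\frac kn-3nc_n\Bigr)\ge0=h_I.
\]
Apply \eqref{eq:subadd} to finitely many components and the intervals between them, and pass to the limit. This yields
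\[
h_{[0,1]}\le\int_{[0,1]\setminus O}\bar h\le\int_0^1g=\frac kn\alpha'-3c_n\kappa(n-\alpha').
\]
Since $\alpha'\ge\alpha$ and $3c_n\kappa\le m/n$, we get $\alpha'-h_{[0,1]}\ge\frac mn\alpha+3c_n\kappa(n-\alpha)$. This contradicts \eqref{eq:upper}.
\end{proof}

\subsection{Examples}
From here on $\delta$ is an ordinary small number.

\begin{proof}[Proof of Proposition~\ref{pr:ex}]
(i) Let $A$ be the $\delta^w$-neighborhood of $W$ in the unit ball, and let $\alpha=w\dim W+n(1-w)$. A $\rho$-ball contains a proportion $O(\rho)$ of $A$, so \eqref{eq:size} and \eqref{eq:ncA} hold. For $V\in\PC(W,\delta^w)$, the set $\pi_VA$ lies within $O(\delta^w)$ of a subspace of $V$ of dimension $r-1\le\frac mn\dim W$. So its covering exponent is at most $(r-1)w+m(1-w)\le\frac mn\alpha$.

(ii) Let $w=\frac{n-\alpha}{n-\kappa}$. Let $A$ be the $\delta^w$-neighborhood of a cubic grid with $\asymp\delta^{-\kappa w}$ points in $\Ball(0,\frac12)$. Then $\NC_\delta(A)\asymp\delta^{-\alpha}$. For $\rho\le1$, the proportion of $A$ in a $\rho$-ball is
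\[
\ll\rho^n+\delta^{\kappa w}\min(1,\rho\delta^{-w})^n\ll\rho^\kappa.
\]
Every projection has covering exponent at most
\[
\kappa w+m(1-w)=\frac mn\alpha+\frac{n-m}{n(n-\kappa)}\kappa(n-\alpha),
\]
and $n-m\le n-\kappa$.
\end{proof}

\section{Projection of fractal sets}

The passage to Hausdorff dimension follows the usual lines; compare \cite[\S5]{He}.

\begin{proof}[Proof of Corollary~\ref{cr:haus}]
Let $0<\alpha'<\alpha$, $\kappa'=\min\{\kappa,\alpha'\}$ and $0<t<\frac mn\alpha'+c_n\kappa'(n-\alpha')$. Let $\epsilon\le1$ be given by Theorem~\ref{thm:main} for $\alpha'$ and $\kappa'$. After rescaling, Frostman's lemma gives a probability measure $\nu$ on a compact subset of $A\cap\Ball(0,\frac12)$ with $\nu(\Ball(x,\rho))\ll\rho^{\alpha'}$.

Let $\delta=2^{-R}$. Sort the dyadic $\delta$-cubes of mass at least $\delta^{n+1}$ into $O(R)$ classes, so that masses within a class agree up to a factor $2$. Keep the classes of total mass at least $\delta^{\epsilon/2}$. The mass discarded is $O(R\delta^{\epsilon/2})$. For large $R$, the union of each remaining class satisfies \eqref{eq:size} and \eqref{eq:ncA} with $\alpha'$ and $\kappa'$. Apply Theorem~\ref{thm:main} to each class. For $V$ outside a set of measure $O(R\delta^\epsilon)$, every union $S_R\subset V$ of at most $2^{Rt}$ balls of radius $\delta$ then satisfies
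\[
\nu(\pi_V^{-1}S_R)\ll R\,2^{-R\epsilon/2}.
\]
By the Borel--Cantelli lemma, $\mu$-almost every $V$ has this property for all large $R$.

If such a $V$ had $\dim_{\mathrm H}\pi_V(A)<t$, then for every $R_0$ we could cover $\pi_V(A)$ by sets $S_R$, $R\ge R_0$, of this form. This would give $1\ll\sum_{R\ge R_0}R\,2^{-R\epsilon/2}$, which is false for large $R_0$. So $\dim_{\mathrm H}\pi_V(A)\ge t$ almost everywhere. It remains to let $t$ and $\alpha'$ tend to their upper limits along sequences.
\end{proof}

\end{document}
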